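\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\def\ra{\rightarrow}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\Br{\mathrm{Br}}
\def\Pic{\mathrm{Pic}}
\def\Bl{\mathrm{Bl}}
\def\Eu{\mathrm{Eu}}
\def\Ch{\mathrm{Ch}}
\def\hG{\widehat{\Gamma}}
\def\tY{\tilde{Y}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\title[Stably rational fourfolds in families]{Rationality in families of stably rational fourfolds}
\author{Claude}
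\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective family of complex fourfolds over a connected base in which three kinds of fibers are dense: rational, stably rational but not rational, and not stably rational. In a second family every fiber is stably rational, the very general fiber is not rational, and the rational fibers are dense.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to separate rationality from stable rationality within one smooth family. Hassett, Pirutka, and Tschinkel \cite{HPT} found families of smooth complex projective fourfolds in which the rational fibers are dense and the very general fiber is not stably rational. Many such families are now known \cite{Sch19,Pau}, and both properties specialize in smooth families \cite{KT,NS}. Cubic fourfolds also include rational and irrational members \cite{KKPY}, but stable rationality of the very general one is open. Stably rational varieties that are not rational exist in dimension three \cite{BCSS}, and certain products of threefolds with a line give examples in dimension four \cite{CKPZ,GX,TZ}. To our knowledge, no such variety was known to deform to a rational one.

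As in \cite{HPT}, a {\em quadric surface bundle} over a smooth projective rational surface $S$ is a flat family of quadrics $\pi:X\ra S$ in a $\bP^3$-bundle $\bP(V)\ra S$, with smooth generic fiber. We write $D\subset S$ for its degeneracy divisor.

\begin{theo}\label{theo:main}
There is a smooth projective family $\cX\ra B$ of complex fourfolds over a smooth connected variety, whose fibers are quadric surface bundles, such that:
\begin{enumerate}
\item the very general fiber is not stably rational;
\item the rational fibers are dense for the Euclidean topology;
\item the fibers that are stably rational but not rational are also dense for the Euclidean topology.
\end{enumerate}
\end{theo}

Assertions (1) and (2) are the conclusions of \cite[Theorem 1]{HPT}. Moreover, rationality is not deformation invariant even among stably rational fourfolds:

\begin{theo}\label{theo:stable}
There is a second smooth projective family $\cX'\ra B$ of quadric surface bundles such that:
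\begin{enumerate}
\item every fiber is stably rational;
\item the very general fiber is not rational;
\item the rational fibers are dense for the Euclidean topology.
\end{enumerate}
\end{theo}

Explicitly, let $f,a_1,b_1,a_2,b_2$ be quadratic polynomials in $t$ and put
$$F_0=x_0(x_0+3x_1)^2,\quad F_1=x_1(x_1+3x_0)^2,\quad G_k=a_kF_0+b_kF_1.$$
The fibers are smooth models, over blowups of $\bP^1_x\times\bP^1_t$, of
\begin{align}
x_0y_1^2+fx_1y_2^2+G_1y_3^2+G_2y_4^2&=0,\label{eqn:X}\\
x_0y_1^2+x_1y_2^2+fG_1y_3^2+G_2y_4^2&=0.\label{eqn:X'}
\end{align}

There are three ingredients. First, \eqref{eqn:X'} is birationally fibered in quartic del Pezzo surfaces, which are stably rational by a theorem of Tschinkel and Zhang \cite{TZ}. Second, \eqref{eqn:X} and \eqref{eqn:X'} become birational along a dense set of Noether--Lefschetz loci. Third, we need an obstruction to rationality that is not a stable invariant:

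\begin{theo}\label{theo:crit}
Let $\pi:X\ra S$ be a quadric surface bundle with $X$ smooth and $2K_S+D$ nef and big. Assume that $\pi$ deforms, through quadric surface bundles with smooth total space, to one with a rational section. If $X$ is rational then $\pi$ has a rational section.
\end{theo}

Its proof, in Sections~\ref{sect:gen}--\ref{sect:quadric}, equips the atoms of Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} with lattices from topological $K$-theory. It starts from Iritani's formal blowup theorem \cite{Ir23} and follows his conjectural analytic picture \cite{IrICM}. Integral structures on the transcendental part of atoms appear in \cite{OAI,Gue}; we need the algebraic part as well. The closest result to Theorem~\ref{theo:crit} is the irrationality theorem for conic bundle threefolds in \cite{CKPZ}. Fibrations in quartic del Pezzo surfaces were used in \cite{TZ} to construct stably rational cubics, and also stably rational, irrational intersections of two quadrics over $\bC(t)$.

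We do not determine all the stably rational fibers of $\cX$, and we do not decide whether rationality can jump in smooth projective families of threefolds.

\section{Generalities}\label{sect:gen}

Let $Y$ be a smooth connected complex projective variety and $H_Y$ its even cohomology with complex coefficients. Let $K(Y)$ be its topological $K^0$-group modulo torsion. It has a weight zero Hodge structure, via the Chern character, and a unimodular Euler form $\chi$. A Hodge sublattice is {\em admissible} if $\chi$ is unimodular on it. For admissible $F'\subset F$, we identify $F/F'$ with the left or the right orthogonal of $F'$ in $F$. Both give the same form, whose inverse is the restriction of $(\chi|_F)^{-1}$ to $(F/F')^\vee$.

\subsection{The quantum connection}
For $\tau\in H_Y$, let $\tau_2$ and $\tau'$ be its parts of degree $2$ and $\ge4$. The structure constants of the quantum product $\star_\tau$ are series $\sum c_{\beta,m}e^{\tau_2\cdot\beta}\tau'^m$ over effective classes $\beta$ and multi-indices $m$. By the dimension axiom, nonzero terms satisfy
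\begin{equation}\label{eqn:dim}
|m|-C\le c_1(Y)\cdot\beta\le C(|m|+1).
\end{equation}
Call $Y$ {\em convergent} if $|c_{\beta,m}|\le C^{1+|\beta|+|m|}$ for some $C$. The interior $M_Y$ of the domain of absolute convergence is then nonempty. It is contractible, since it retracts onto its convex slice $\tau'=0$.

Let $\omega$ be a nef integral class such that $c_1(Y)+k\omega$ is ample for $k\gg0$. Put $\star_{t,\tau}=\star_{\tau+\omega\log t}$.

\begin{lemm}\label{lemm:conv}
Fix $\tau^\circ\in H^2(Y)$, or any $\tau^\circ\in H_Y$ if $\omega$ is ample. Then $Y$ is convergent if and only if $\star_{t,\tau}$ is a convergent power series in $t$ and $\tau-\tau^\circ$. In this case $\tau+\omega\log t\in M_Y$ for $(t,\tau)$ near $(0,\tau^\circ)$, $t\neq0$.
\end{lemm}

\begin{proof}
By \eqref{eqn:dim}, nonzero terms have $|\beta|\le C(1+|m|+\omega\cdot\beta)$. For ample $\omega$ they have $|\beta|+|m|\le C(1+\omega\cdot\beta)$. This gives necessity and the last assertion. Conversely, a Laurent polynomial of degree $N$ that is bounded by $1$ on a fixed open set has coefficients at most $C^{N+1}$. Apply this and Cauchy's estimate to the coefficient of $t^d\tau'^m$, a Laurent polynomial in the exponentials of the coordinates of $\tau_2$. For ample $\omega$, apply it to the whole coefficient of $t^d$.
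\end{proof}

Let $Y$ be convergent. Let $\mu$ act on $H^{2k}$ by $k-\frac12\dim Y$, and put $\Eu=c_1(Y)+\sum(1-k)\tau_{2k}$ and $U=\Eu\,\star_\tau$. {\em Flat sections} are the solutions $s(\tau,z)$, multivalued in $z\in\bC^\times$, of
$$\partial_xs=-z^{-1}x\star s\quad(x\in H_Y),\qquad z\partial_zs=(z^{-1}U-\mu)s.$$
The integrability of this system includes the identity
\begin{equation}\label{eqn:dU}
\partial_xU=x\star{}+[x\star,\mu].
\end{equation}
Put $\Ch=\sum(2\pi i)^k\mathrm{ch}_k$ and $\hG_Y=\prod\Gamma(1+\delta)$, over the Chern roots $\delta$ of $Y$. Following \cite{Ir09,GGI}, we identify $K(Y)_\bC$ with the space of flat sections by requiring
$$s_F\sim e^{-\tau/z}z^{-\mu}z^{c_1(Y)}\hG_Y\Ch(F)$$
as $\tau\in H^2(Y)$ tends to the large radius limit. The Poincar\'e pairing then satisfies
\begin{equation}\label{eqn:pair}
(s_F(e^{-\pi i}z),s_G(z))=(2\pi)^{\dim Y}\chi(F,G).
\end{equation}
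In the variables $(t,\tau)$ the connection has a logarithmic pole along $t=0$, with nilpotent residue $\omega/z$. Thus $s^0=\lim_{t\ra0}t^{\omega/z}s$ exists. It is flat for $\star_{0,\tau}$, and has the same normalization as $s$.

\subsection{Growth and atoms}
For a flat section $s$ and $\theta\in\bR$, put
$$h_s(\tau,\theta)=\lim_{r\ra0}r\log\|s(\tau,re^{i\theta})\|,\qquad F_c(\tau,\theta)=\{s:h_s\le c\}.$$
The {\em exponents} are the numbers $-\re(\lambda e^{-i\theta})$, for $\lambda$ an eigenvalue of $U$. We have:
\begin{itemize}
\item[(G1)] For $s\ne0$ the limit exists and is an exponent, and $\dim F_c$ is the number of exponents $\le c$, with multiplicity. This is Perron's theorem on asymptotically constant systems \cite[Ch.~IV]{Cop}, in the variable $1/r$.
\item[(G2)] By Gronwall's inequality, $h_s$ is locally Lipschitz in $(\tau,\theta)$, uniformly in $s$. Hence $F_c$ is locally constant where $c$ is not an exponent.
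\item[(G3)] If $c$ is not an exponent, $F_{-c}(\tau,\theta-\pi)$ is the left orthogonal of $F_c(\tau,\theta)$. This follows from \eqref{eqn:pair} and (G1).
\end{itemize}
Call $(\tau,\theta)$ {\em generic} if $U$ has the maximal number of distinct eigenvalues and these give distinct exponents. Call $Y$ {\em tame} if it is convergent and, at some generic pair, each $F_c$ is spanned by an admissible sublattice of $K(Y)$. The graded pieces of this filtration of $K(Y)$ are the {\em atoms} of $Y$. The following is a form of the mutation property of \cite{GGI,SS}.

\begin{prop}\label{prop:indep}
If $Y$ is tame, the filtration is admissible at every generic pair. Up to order and Hodge isometry, the atoms do not depend on the pair.
\end{prop}

\begin{proof}
The locus in $M_Y$ with the maximal number of eigenvalues is connected. By (G2), it suffices to fix $\tau$ and vary $\theta$. Start from a generic $\theta$ with admissible filtration and exponents $h_1(\theta)<\dots<h_k(\theta)$. Let $A_j$ be the left orthogonal of the $(j-1)$st step in the $j$th.

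For $0\ne s\in A_j\otimes\bC$, (G3) gives $h_s=h_j$ at $\theta$ and at $\theta-\pi$. By (G1) and (G2) this persists near both angles. The Phragm\'en--Lindel\"of theorem, on sectors of opening slightly less than $\pi$, gives $h_s\le h_j$ on $[\theta-\pi,\theta]$. Counting dimensions, every $F_c$ on this interval is spanned by some of the $A_j$. On any such sum $\chi$ is block triangular with unimodular diagonal blocks. Hence the sum is admissible, and the graded pieces at a generic angle are the $A_j$. Right orthogonals treat $[\theta,\theta+\pi]$ in the same way.
\end{proof}

\begin{exam}\label{exam:tame}
Projective spaces are convergent \cite{Ir07}. They are tame with atoms of rank one, since their filtration is given by a full exceptional collection \cite[Section 5]{GGI}.

A surface $Z$ with $K_Z$ nef has no quantum corrections. Thus $U$ has one eigenvalue, and $Z$ is tame with the single atom $K(Z)$.

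For a curve $C$ of positive genus, only the fiber class of $C\times\bP^1\ra C$ contributes quantum corrections. The class of a fiber generates a square-zero ideal of codimension two, so there are at most two eigenvalues. At $\tau=0$ the connection is the tensor product of those of $C$ and $\bP^1$. Hence $C\times\bP^1$ is tame with two atoms of rank two.
\end{exam}

\section{Atoms of rational fourfolds}\label{sect:atoms}

Our goal in this section is:

\begin{prop}\label{prop:rational}
A smooth projective rational fourfold is tame. Each of its atoms of rank at least three is Hodge isometric to $K(Z)$ for some smooth projective surface $Z$.
\end{prop}

We proceed in three steps:
\begin{itemize}
\item sum Iritani's formal decomposition for a center of codimension two;
\item compute its effect on $K$-theory;
\item reduce weak factorization to centers of codimension two.
\end{itemize}

Let $\iota:Z\hookrightarrow Y$ be smooth and connected of codimension two, with normal bundle $N$. Let $\varphi:\tY\ra Y$ be the blowup, $j:E\hookrightarrow\tY$ the exceptional divisor, and $p:E\ra Z$ the projection. Write $(a,b)$ for $\varphi^*a+j_*p^*b\in H_{\tY}$. Fix an ample $\omega$ on $Y$, and use its pullbacks to introduce $t$ on $\tY$ and $Z$.

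\begin{theo}\cite[Theorem 5.18]{Ir23}\label{theo:iritani}
There are an invertible formal change of variables $(t,\tilde\tau)\mapsto(t,\tau,\varsigma)$, centered at $t=0$, $\tilde\tau=\pi iE$, and an isomorphism $\Psi:H_{\tY}\ra H_Y\oplus H_Z$ over $\bC[[z,t,\tilde\tau-\pi iE]]$, identifying the quantum connections. At the center we have $\tau=\tau^\circ\in H^{\ge4}(Y)$, $\varsigma=\varsigma^\circ\in1+H^{\ge4}(Z)$, and
\begin{equation}\label{eqn:lead}
z^\mu\Psi z^{-\mu}(a,b)=(a,ib)+O(z).
\end{equation}
\end{theo}

This is the case $r=2$ of the cited theorem, with $Q^\beta=t^{\omega\cdot\beta}$ and $\mathfrak q=-1$. Homogeneity permits this specialization and turns the asymptotics in $\mathfrak q^{-1}$ into \eqref{eqn:lead}. The term $\pi i\,c_1(N)$ in Iritani's $\varsigma$ cancels the signs $\mathfrak q^{-c_1(N)\cdot d}$ in his Novikov variables for $Z$.

\subsection{Summation}
The Borel transform of $\sum\Psi^{(k)}z^k$ is $\psi(\zeta)=\sum\Psi^{(k)}\zeta^k/k!$. Call the series {\em summable} if $\psi$ is holomorphic and $O(e^{c|\zeta|})$ on an $\epsilon$-neighborhood of the ray $\rho=e^{\pi i/4}\bR_{\ge0}$.

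At the center, the connection on $H_Y\oplus H_Z$ has fundamental solution
\begin{equation}\label{eqn:center}
e^{-\tau^\circ/z}z^{-\mu}z^{c_1(Y)}\oplus e^{-\varsigma^\circ/z}z^{-\mu}z^{c_1(Z)}.
\end{equation}
So there $\Psi$ and $\Psi^{-1}$ solve linear differential systems with rational coefficients whose exponential factors are $1$ and $e^{\pm1/z}$. By the $k$-summation theorem \cite[Ch.~7]{PS}, they are $1$-summable in every nonreal direction, hence summable.

The next lemma propagates this away from the center. Gevrey estimates are used for a similar purpose in \cite{Ir07}.

\begin{lemm}\label{lemm:sum}
Let $A,A'$ be matrices over $\bC[[y]]$, $y=(y_1,\dots,y_l)$, that are nilpotent at $y=0$. Let $\Psi$ be an invertible matrix over $\bC[[z,y]]$ with
$$z\textstyle\sum y_k\partial_{y_k}\Psi=\Psi A-A'\Psi.$$
If $A$ converges and $\Psi|_{y=0}$ is summable, then $A'$ converges and $\Psi$ is summable, holomorphically and uniformly for small $y$.
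\end{lemm}

\begin{proof}
A subscript $m$ denotes the part of degree $m$ in $y$, and $|\cdot|$ the supremum over the unit polydisc. The operator $\nu(g)=gA_0-A'_0g$ satisfies $\nu^n=0$ for some $n$. The equation says that $\psi(0)A=A'\psi(0)$ and that, for $m\ge1$,
\begin{equation}\label{eqn:rec}
\psi_m=\sum_{k=1}^n m^{-k}\nu^{k-1}\partial_\zeta^k\sum_{j=1}^m(\psi_{m-j}A_j-A'_j\psi_{m-j}).
\end{equation}
Put $d(\zeta)=1-\mathrm{dist}(\zeta,\rho)/\epsilon$, and use the Nagumo norms
$$\|g\|_k=\sup_{d(\zeta)>0}|g(\zeta)|e^{-c|\zeta|}d(\zeta)^k.$$
They decrease with $k$, and Cauchy's estimate gives $\|\partial_\zeta g\|_{k+1}\le C(k+1)\|g\|_k$. Set
$$u_m=\|\psi_m\|_{nm},\qquad v_m=u_m+|A_m|+|A'_m|,\qquad w_m=\sum_{0<j<m}v_jv_{m-j}.$$
In \eqref{eqn:rec}, the $k$ derivatives cost $O(m^k)$ for $j<m$ and $O(1)$ for $j=m$. Together with $\psi(0)A=A'\psi(0)$, this gives
$$u_m\le\tfrac Cm(|A_m|+|A'_m|)+Cw_m,\qquad|A'_m|\le C(|A_m|+u_m+w_m).$$
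For large $m$ the term $\frac Cm|A'_m|$ can be absorbed. Enlarging $C$, we get $v_m\le C^m+Cw_m$ for all $m\ge1$. Thus $\sum_{m\ge1}v_mx^m$ is majorized by the analytic solution of $v=Cx/(1-Cx)+Cv^2$, $v(0)=0$. The assertion follows on the region $d(\zeta)>1/2$.
\end{proof}

\subsection{The blowup formula}

\begin{prop}\label{prop:blowup}
Assume that $Z$ is tame. Then $\tY$ is tame if and only if $Y$ is. In this case the atoms of $\tY$ are those of $Y$ together with those of $Z$.
\end{prop}

\begin{proof}
{\em Convergence.} Suppose $\tY$ is convergent. Apply Lemma~\ref{lemm:sum} with $y=(t,\tilde\tau-\pi iE)$, where $A/z$ and $A'/z$ are the connection matrices along the radial vector field. Evaluating $A'$ on the unit gives $\omega$ plus the radial derivative of $(\tau,\varsigma)$. So the change of variables converges. The convergent matrix $\Psi|_{z=0}$ conjugates the quantum multiplications, so $Y$ is convergent by Lemma~\ref{lemm:conv}. If $Y$ and $Z$ are convergent, argue in the same way with $\Psi^{-1}$ and $y=(t,\tau-\tau^\circ,\varsigma-\varsigma^\circ)$.

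We may now assume that all three are convergent. The Laplace integral $z^{-1}\int_\rho e^{-\zeta/z}\psi\,d\zeta$ is defined for small $z$ with $|\arg z|<\pi/8$. It satisfies the same differential equations as $\Psi$ and is asymptotic to $\Psi$. In particular, it and its inverse are bounded. It induces an isomorphism of flat sections
$$\Phi:K(\tY)_\bC\ra K(Y)_\bC\oplus K(Z)_\bC$$
preserving the growth filtrations for small $y$ and $\theta$. Letting $t\ra0$, we may compute $\Phi$ on the sections $s^0$ at the center.

\smallskip
{\em Computation of $\Phi$.} We claim that
\begin{equation}\label{eqn:Phi}
\Phi(\varphi^*G)=(G,*),\qquad\Phi(j_*p^*G\otimes\cO(E))=(0,-2\pi G)
\end{equation}
for $G$ in $K(Y)$ and $K(Z)$, respectively. Compare the computations of Shen and Shoemaker \cite{ShSh}.

Take $t=0$ and $\tilde\tau=-E\log q$. Multiple covers of the fibers of $p$ do not contribute to two-point invariants, as their virtual dimension exceeds $\dim E\times_ZE$. The fibers themselves give
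$$E\star(a,b)=(-\iota_*b,\ \iota^*a+(c_1(N)+q)b).$$
At $z=1$, the section $s_F^0$ is the solution of $q\partial_qs=E\star s$ that is asymptotic to $q^E\hG_{\tY}\Ch(F)$ as $q\ra0$.

Let $\delta_1,\delta_2$ be the Chern roots of $N$. By Riemann--Roch and the relation $T_{\tY}-\varphi^*T_Y=j_*(\cO_E(E)-p^*N)$ in $K$-theory, both classes $F$ in \eqref{eqn:Phi} satisfy
$$\hG_{\tY}\Ch(F)=\varphi^*v+j_*\frac{g(E)-g(0)}E,\qquad g(0)=\iota^*v.$$
Here, respectively,
\begin{align*}
v&=\hG_Y\Ch(G),&g(u)&=\iota^*v\,\Gamma(1+u)\prod_k\frac{\Gamma(1+\delta_k-u)}{\Gamma(1+\delta_k)};\\
v&=0,&g(u)&=\hG_Z\Ch(G)(e^{2\pi iu}-1)\Gamma(1+u)\prod_k\Gamma(1+\delta_k-u).
\end{align*}
Put $m(u)=g(u)/((u-\delta_1)(u-\delta_2))$, so that $m(u-1)=g(u)/u$. For $q=e^{-\pi i}x$, $x>0$, the solution is
$$a=v+\frac{\iota_*}{2\pi i}\int m(u)q^u\frac{du}u,\qquad b=-\frac1{2\pi i}\int m(u)q^u\,du.$$
The integrals run upwards along $\re u=-1/2$, where the integrands decay exponentially. Indeed, $q\partial_qa=-\iota_*b$ is clear. The equation for $b$ follows from $m(u-1)=g(u)/u$ by moving the contour across $u=0$. The same move gives the behavior as $x\ra0$. It is the required one because
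$$p_*k(E)=-\Res_{u=0}\frac{k(u)}{(u-\delta_1)(u-\delta_2)}$$
for every power series $k$.

Now let $x\ra\infty$. In the first case $(a,b)=(v,0)+O(x^{-1/2})$. In the second, $b$ is $\hG_Z\Ch(G)$ times the Barnes integral for the confluent hypergeometric function,
$$\int\frac{\Gamma(\delta_1-u)\Gamma(\delta_2-u)}{\Gamma(-u)}x^udu=2\pi i\,e^{-x}x^{\delta_1+\delta_2}(1+O(x^{-1})),$$
and $a=\iota_*\int_x^\infty b\,dx/x=O(e^{-x}x^{-1/2})$. By homogeneity,
$$s^0(q,z)=z^{-\mu}z^{\varphi^*c_1(Y)}s^0(q/z,1).$$
Put $q=e^{-\pi i}$, apply \eqref{eqn:lead}, and compare with \eqref{eqn:center} as $z\ra0^+$. After conjugation by $z^\mu$, the parts of $\tau^\circ$ and $\varsigma^\circ$ of degree $\ge4$ contribute $1+O(z)$. Since $\iota^*c_1(Y)=c_1(Z)+c_1(N)$, we obtain \eqref{eqn:Phi}.

\smallskip
{\em Conclusion.} The classes in \eqref{eqn:Phi} give Orlov's decomposition: $K(Z)$ is an admissible sublattice of $K(\tY)$, with quotient $K(Y)$. Choose small $y$ and $\theta$ that are generic for all three varieties. The exponents of $Z$ are near $-1$, and those of $Y$ are near $0$. By \eqref{eqn:Phi}, the filtration of $K(\tY)_\bC$ consists of that of $K(Z)_\bC$, followed by the preimage of that of $K(Y)_\bC$. Now apply Proposition~\ref{prop:indep}.
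\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rational}]
Every surface is related to one in Example~\ref{exam:tame} by blowing points up and down. Hence every surface is tame, and its atoms of rank $\ge3$ have the required form.

By weak factorization \cite{AKMW}, our fourfold is related to $\bP^4$ by blowups and blowdowns of smooth projective fourfolds along smooth connected centers. Suppose a center $Z\subset Y$ has dimension at most one. Two general hypersurfaces of large degree through $Z$ cut out a smooth connected surface $W$. Let $W'\subset\Bl_ZY$ be the proper transform of $W$ and $Z'\subset\Bl_WY$ the preimage of $Z$. Then
$$\Bl_{W'}\Bl_ZY=\Bl_{Z'}\Bl_WY,$$
as both are the blowup of the product of the two ideals. Here $W'$ is a smooth surface and $Z'$ is smooth of dimension $\dim Z+1$. Repeating if necessary, we may assume that all centers are surfaces. Proposition~\ref{prop:blowup} then applies at each step.
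\end{proof}

\section{Quadric surface bundles}\label{sect:quadric}

Here we prove Theorem~\ref{theo:crit}; let $\pi:X\ra S$ be as in its statement.

Suppose a fiber has corank $k>0$. Since $X$ is smooth, the two partial derivatives of the quadratic form along $S$ have no common zero on the singular locus $\bP^{k-1}$ of the fiber. Thus either $k=1$ and $D$ is smooth at that point, or $k=2$ and $D$ has a node. Also $D\ne0$, so the discriminant is not a square. It follows that $H^2(X,\bQ)$ is spanned by $H^2(S,\bQ)$ and the hyperplane class $h$ of the bundle of lines $\bP(V)$.

Write $[X]=2h+L=2\xi$, with $L\in\Pic(S)$. Let $\varepsilon_1,\dots,\varepsilon_4$ be the Chern roots of $V$ minus $L/2$, and $e_1,e_2$ their first two elementary symmetric functions. Then
$$e_1=-D/2,\qquad c_1(X)=2\xi+\kappa,\qquad\kappa:=-(K_S+D/2),$$
and, for every power series $k$,
\begin{equation}\label{eqn:push}
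\pi_*k(\xi)=\Res_{u=0}\frac{2u\,k(u)}{\prod(u+\varepsilon_l)}.
\end{equation}
The Poincar\'e pairing is nondegenerate on $R=H_S\oplus H_S\xi\oplus H_S\xi^2$. By duality, $R$ contains all even cohomology outside degree four, and $\xi^3+e_1\xi^2+e_2\xi=0$. So $H_X=R\oplus P$, where $P=R^\perp\subset H^4(X)$ is annihilated by the classes of positive degree in $R$.

We introduce $t$ using the pullback $\omega$ of an ample class on $S$.

\subsection{The vertical product}

\begin{lemm}\label{lemm:vert}
At $t=0$ and $\tau=\xi\log q$, classes from $S$ act by cup product, and
$$\xi\star\xi=\xi^2+2q,\qquad\xi\star\xi^2=\xi^3+2q(\xi-e_1),\qquad\xi\star P=0.$$
\end{lemm}

\begin{proof}
The first assertion follows from the divisor axiom, as divisors generate $H_S$. Write $\xi\star=\xi+\sum_{d>0}q^dT_d$. The operator $T_d$ is $H_S$-linear, self-adjoint, of degree $2-4d$. So $T_d=0$ for $d\ge2$, and $T_1P=0$.

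The virtual class of lines is the Euler class $4xy(x+y)$ on the Grassmann bundle $\mathrm{Gr}(2,V)$. Here $x,y$ are the Chern roots of the dual tautological bundle, plus $L/2$. Integration over the universal line sends $1,\xi,\xi^2$ to $0,1,x+y$. The classes $4xy(x+y)^k$, $k=1,2,3$, push forward to $0,4,-8e_1$ on $S$. Hence
$$\pi_*(T_1\xi^k)=0,\quad\pi_*(\xi T_1\xi)=0,\quad\pi_*(\xi T_1\xi^2)=4,\quad\pi_*(\xi^2T_1\xi^2)=-8e_1.$$
Since $\pi_*\xi^2=2$ and $\pi_*\xi^3=-2e_1$, we get $T_1\xi=2$ and $T_1\xi^2=2(\xi-e_1)$.
\end{proof}

Thus at $(t,\tau)=(0,0)$ the algebra $(R,\star)$ is
$$H_S[\xi]/\big(\xi(\xi^2+e_1\xi+e_2-4)\big).$$
The eigenvalues of $U$ are $0$ and $\pm4$, the latter each of multiplicity $\dim H_S$. The generalized $0$-eigenspace contains $P$ and is killed by $\xi\star$. In terms of cup products, its idempotent is
\begin{equation}\label{eqn:idem}
e=\tfrac12-\tfrac14(\xi^2+e_1\xi+e_2),\qquad\text{so that}\quad\mu e=-1.
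\end{equation}

From now on $X$ is rational, hence tame.

\subsection{The middle eigenvalue}
For conic bundles, the role of nefness in a statement of the following kind was found in \cite{CKPZ}.

\begin{prop}\label{prop:nosplit}
For $(t,\tau)$ near $(0,0)$, the operator $U$ has only one eigenvalue near $0$.
\end{prop}

\begin{proof}
Let $\Pi$ be the spectral projector for the eigenvalues near $0$, and $\bar\lambda$ their mean. We must show that $\phi=\tr\Pi(U-\bar\lambda)^k$ vanishes for each $k\ge2$. Holomorphic functions $g$ of $U$ commute with $x\star$, so \eqref{eqn:dU} gives $\partial_x\tr g(U)=\tr(g'(U)\,x\star)$. Therefore $\phi$ is killed by the vector fields $1$ and $(\mathrm{id}-\Pi)x$, $x\in H_X$, and $\partial_{\Eu}\phi=k\phi$.

Suppose $\phi\ne0$. Its lowest nonzero coefficient in $t$ satisfies the same equations at $t=0$. By the divisor axiom, this coefficient is a finite sum of functions $\phi_\gamma(\tau)$, indexed by effective classes $\gamma$ on $S$, with $\partial_\delta\phi_\gamma=(\delta\cdot\gamma)\phi_\gamma$ for $\delta\in H^2(S)$. The equations at $t=0$ are invariant under translation by $H^2(S)$, so each $\phi_\gamma$ satisfies them. Choose $\phi_\gamma\ne0$, and consider the vector field $\eta=\Pi(\Eu-\kappa)$ at $t=0$. Since $-\kappa$ is nef,
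$$\partial_\eta\phi_\gamma=c\,\phi_\gamma,\qquad c=k-\kappa\cdot\gamma>0.$$

Note that $\eta(0)=2\Pi\xi=0$. The lowest homogeneous part of $\phi_\gamma$ is therefore an eigenfunction, with eigenvalue $c$, for the linear part $y\mapsto\partial_y\eta(0)$ of $\eta$. It is invariant under translation by $W=\bC\cdot1+\ker\Pi(0)\subset R$. A complement to $W$ is $H^2(S)\oplus H^4(S)\oplus P$. We compute the linear part on this complement, modulo $W$.
\begin{itemize}
\item For $y\in H^{2l}(S)$, $l=1,2$, the operator $\partial_yU=(1-l)y$ commutes with $U$. So $\partial_y\Pi=0$ and $\partial_y\eta\equiv(1-l)y$.
\item For $y'\in P$ we have $(y',\Pi\kappa)=(\kappa y',\Pi1)=0$, so $(y',\eta)=(Uy',\Pi1)$. At the origin $Uy'=0$. For $y\in P$, \eqref{eqn:dU} and \eqref{eqn:idem} give
$$(y',\partial_y\eta)=(y',\,y\star e+y\star\mu e-\mu(y\star e))=(y',y-y)=0.$$
So $\partial_y\eta$ has no component in $P$.
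\end{itemize}
The induced endomorphism of the complement has only the eigenvalues $0$ and $-1$. It has no positive eigenvalue on polynomials, a contradiction.
\end{proof}

\subsection{The middle atom}

\begin{prop}\label{prop:middle}
The lattice
$$A=\{v\in K(X):\pi_!v=\pi_!(v(-h))=0\}$$
is an atom of $X$.
\end{prop}

\begin{proof}
Let $G\in K(S)_\bC$. Consider $s^0=s^0_{\pi^*G}$ at $\tau=\xi\log q$ and $z=1$. It takes values in $R$, so it is determined by $f_k=\pi_*(\xi^ks^0)$, $k=0,1,2$. With $\vartheta=-q\partial_q$, Lemma~\ref{lemm:vert} turns flatness into
$$f_1=\vartheta f_0,\quad f_2=\vartheta^2f_0-2qf_0,\quad(\vartheta^3+e_1\vartheta^2+e_2\vartheta)f_0=q(4\vartheta-2)f_0.$$
The solution is
$$f_0=\frac{\hG_S\Ch(G)}{2\pi i}\int_{\re u=1}\frac{\prod\Gamma(u+\varepsilon_l)}{\Gamma(2u)}q^{-u}du.$$
The equation follows from $\Gamma(u+1)=u\Gamma(u)$. The residue at $u=0$ gives the correct behavior as $q\ra0$, by \eqref{eqn:push} and
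$$\hG_X=\hG_S\prod\Gamma(1+\xi+\varepsilon_l)\big/\Gamma(1+2\xi).$$
Move the contour to $\re u=\sqrt q$. Stirling's formula gives $f_k=O(q^Ce^{-2\sqrt q})$ as $q\ra+\infty$. By homogeneity, $s^0(q,z)=z^{-\mu}z^\kappa s^0(q/z^2,1)$. Hence $h_{s^0}\le-2$ at $\tau=0$, $\theta=0$. Replacing $q$ by $e^{2\pi i}q$ multiplies Chern characters by $e^{-\xi}$. So the same bound holds for $\pi^*G(h)$ at $\theta=-\pi$.

We pass to small $t>0$, keeping $\tau=0$. We have $t\partial_ts=-z^{-1}(\omega+O(t))s$. Apply Gronwall's inequality to $t^{\omega/z}s$ on $(0,|z|^n]$, for a large fixed $n$. It gives $\|s\|\le|z|^{-C}\|s^0\|$ at $t=|z|^n$. From there on use $t^{\mu/5}s$, whose equation has matrix $\mu/5+z^{-1}O(t^{1/5})$. We obtain
$$h_s(\omega\log t,\theta)\le h_{s^0}(0,\theta)+Ct^{1/5}.$$
For small $t$ the exponents at $\theta=0$ and $\theta=-\pi$ are near $-4$, $0$, and $4$. Counting dimensions, $F_{-1}$ is spanned by $\pi^*K(S)$ at $\theta=0$ and by $\pi^*K(S)(h)$ at $\theta=-\pi$. By (G3), the lattice in $F_1/F_{-1}$ at $\theta=0$ is $A$. This remains true at a nearby generic pair, where $F_1/F_{-1}$ is a single graded piece by Proposition~\ref{prop:nosplit}.
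\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:crit}]
Let $Q\simeq\bP^1\times\bP^1$ be a smooth fiber. For $v\in A$, the restriction $v|_Q$ is right orthogonal to $\cO$ and $\cO(1,1)$, and its first Chern class is proportional to $h$. Hence
$$v|_Q=r(v)\big([\cO(-1,0)]+[\cO(0,-1)]\big),\qquad c_2(v)\cdot Q=r(v)^2,$$
for a homomorphism $r:A\ra\bZ$.

This takes an odd value. Indeed, a rational section of a deformation of $\pi$ gives a class in $K(X)$ restricting to a point class on $Q$. We can move it into $A$ by subtracting classes in $\pi^*K(S)$ and $\pi^*K(S)(h)$. This does not change the parity of $c_2\cdot Q$.

Next we recover $r$ from the Euler form. Define the Serre operator $\cS$ of $A$ by $\chi(v,v')=\chi(v',\cS v)$. Via the Chern character, $A_\bC=H_S\,a\oplus P$, where $e^h,1,a$ is a basis of $R$ over $H_S$. In this basis the form $\langle v,v'\rangle=\pi_!(v^\vee v')$ is triangular, with diagonal $1,1,w$, where $w=\langle a,a\rangle$. Relative duality reads
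$$\langle v,v'\rangle^\vee=\langle v',e^{-2\xi-e_1}v\rangle.$$
Cup product with $\xi$ has trace $-e_1$ on $R$, so taking determinants gives $w^\vee=e^{-e_1}w$. By Serre duality on $S$, we get $\cS=e^{K_S-e_1}=e^{-\kappa}$ on $H_S\,a$. The same formula holds on the orthogonal summand $P$, where $\chi$ is symmetric. Thus
$$\chi(v,(\cS-1)^2v)=\kappa^2\,\chi(v|_Q,v|_Q)=2\kappa^2\,r(v)^2,\qquad\kappa^2>0.$$

Since $\rk A\ge3$, Propositions~\ref{prop:rational} and \ref{prop:middle} give a Hodge isometry $A\simeq K(Z)$ for a surface $Z$. On $K(Z)$ the same expression equals $K_Z^2\,\rk(v)^2$. So $r$ is proportional to $\rk$, that is, $r=r(\cO_Z)\rk$, and $r(\cO_Z)$ is odd. The class $v\in A$ corresponding to $\cO_Z$ is a Hodge class. Therefore $c_2(v)$ is an integral class of type $(2,2)$ and of odd degree on $Q$.

Integral Hodge classes of degree four on quadric bundles over surfaces are algebraic \cite[Cor.~8.2]{CTV}; see also \cite[Section 3]{HPT}. So $\pi$ has a multisection of odd degree. By Springer's theorem it has a rational section.
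\end{proof}

\section{The two families}\label{sect:fam}

From here on we use Sections~\ref{sect:gen}--\ref{sect:quadric} only through Theorem~\ref{theo:crit}, and we return to the notation of the introduction. Put
$$x=x_1/x_0,\qquad s=F_1/F_0=\frac{x(x+3)^2}{(3x+1)^2},\qquad g_k=a_k+b_ks.$$
The generic fibers of \eqref{eqn:X} and \eqref{eqn:X'} are obtained from the forms
\begin{equation}\label{eqn:forms}
q=\langle1,fs,g_1,g_2\rangle,\qquad q'=\langle1,s,fg_1,g_2\rangle
\end{equation}
by the cubic extension $\bC(s,t)\subset\bC(x,t)$. Let $\Delta\subset\bP^1_s\times\bP^1_t$ be the union of the two fibers $f=0$ and the four sections $s=0$, $s=\infty$, $g_1=0$, $g_2=0$. It has bidegree $(4,6)$.

Let $B$ be a dense open subset of the space of $b=(f,a_1,b_1,a_2,b_2)$ on which:
\begin{itemize}
\item the curves $G_k=0$ and $g_k=0$ are smooth;
\item the divisors $x_0x_1fG_1G_2=0$ and $\Delta\cup\{t=\infty\}$ have simple normal crossings;
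\item the cross-ratio $a_1b_2/(a_2b_1)$ of the four sections has six distinct critical points, none of them below a node of $\Delta$.
\end{itemize}
The first two conditions hold generically by Bertini's theorem. The last holds because the cross-ratio is a general rational function of degree four.

Homogenizing in $t$, we regard \eqref{eqn:X} and \eqref{eqn:X'} as diagonal forms on sums of line bundles over $\bP^1_x\times\bP^1_t$. Blow up the singular points of the zero divisor of the coefficient $fx_1$, respectively $fG_1$. That coefficient vanishes doubly along the exceptional divisor, and we absorb this square in the corresponding line bundle. The four coefficients now have smooth zero divisors, whose sum $D$ has simple normal crossings. By the Jacobian criterion the total space is smooth.

This defines smooth projective families $\cX\ra B$ and $\cX'\ra B$ of quadric surface bundles. We have blown up nodes of a curve of bidegree $(8,6)$. So in both families $2K_S+D$ is the pullback of $\cO(4,2)$, which is nef and big.

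We now turn to stable rationality. The following theorem extends \cite{BCSS}; the relevant Galois actions were classified in \cite{KST}.

\begin{theo}[Tschinkel--Zhang \cite{TZ}]\label{theo:TZ}
A smooth quartic del Pezzo surface over a field $k$ of characteristic zero is stably rational over $k$ if it has a $k$-point and its geometric Picard group is a stably permutation Galois module.
\end{theo}

\begin{prop}\label{prop:stable}
Every fiber $\cX'_b$ is stably rational.
\end{prop}

\begin{proof}
Let $u=y_3/y_4$ and $k=\bC(t,u)$. The function field of $\cX'_b$ is that of the cubic surface $\Sigma\subset\bP^3_k$ given by
$$x_0y_1^2+x_1y_2^2+\lambda F_0+\nu F_1=0,\qquad\lambda=fa_1u^2+a_2,\quad\nu=fb_1u^2+b_2.$$
Since $F_0-F_1=(x_0-x_1)^3$, the binary cubic $\lambda F_0+\nu F_1$ has discriminant a nonzero constant times $\lambda\nu(\lambda+\nu)^2$. Its roots $\theta_i$, $i\in\bZ/3$, are distinct and different from $0,\infty$, so $\Sigma$ is smooth. Contracting the line $\ell=\{x_0=x_1=0\}$ gives a quartic del Pezzo surface with a $k$-point. Its geometric Picard module is $M=\Pic(\Sigma_{\bar k})/\bZ\ell$. It suffices to show that $M$ is stably permutation.

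Projection from $\ell$ is a conic bundle with degenerate fibers over $0,\infty$, and the $\theta_i$. The four lines
$$y_1=\pm\sqrt{-\lambda}\,(x_0+3x_1),\qquad y_2=\pm\sqrt{-\nu}\,(x_1+3x_0)$$
are sections. Name them $l_1^\pm,l_2^\pm$, the superscript being the product of the two signs. The quadric
$$\sqrt{-\nu}\,(x_1+3x_0)y_1=\pm\sqrt{-\lambda}\,(x_0+3x_1)y_2$$
cuts out six lines: $\ell$, $l_1^\pm$, $l_2^\pm$, and one component $c_i^\pm$ of the fiber over each $\theta_i$. By the formula for the discriminant, a Galois element exchanges the superscripts exactly when it induces an odd permutation of the $\theta_i$.

Let $M_0$ be the permutation module of rank eleven on the $c_i^\pm$, the $l_j^\pm$, and the hyperplane class $h$. The Picard group of the conic bundle is generated by a section and the components of fibers. Each component over $0$ or $\infty$ is coplanar with two of the $l_j^\pm$. Hence $M_0\ra M$ is surjective. Its kernel contains the five elements
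$$r_i=c_i^++c_i^--h,\qquad r^\pm=\sum_ic_i^\pm+l_1^\pm+l_2^\pm-2h,$$
which form a basis of a permutation submodule $M_1$. With $r=\sum r_i$, define $M_0\ra M_1$ by
$$c_i^\pm\mapsto r-r_{i\pm1}+r^\pm,\qquad l_j^\pm\mapsto r^\mp,\qquad h\mapsto r+r^++r^-.$$
This is equivariant, because odd permutations reverse the cyclic order. Substitution shows that it is the identity on $M_1$. So $M_0/M_1$ is free of rank six, hence equal to $M$, and $M\oplus M_1\simeq M_0$.
\end{proof}

\section{The Brauer group of a special fiber}\label{sect:brauer}

We use Schreieder's form of the specialization method \cite[Theorem 1]{Sch18}. Suppose that a complex projective variety specializes to a projective variety $X_0$ with a morphism to a surface. Suppose that the generic fiber is a smooth quadric surface of nontrivial discriminant, and that $H^2_{nr}(\bC(X_0),\bZ/2)\ne0$. Then the original variety is not stably rational. Our $X_0$ is modeled on the example in \cite{HPT}.

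\begin{prop}\label{prop:irr}
The very general fiber $\cX_b$ is not stably rational.
\end{prop}

\begin{proof}
In \eqref{eqn:X}, set $x_0=1$ and $x=(\epsilon\sigma-1)/3$. Replace $b_k$ by $\epsilon^2b_k$ and $y_1,y_2$ by $\epsilon y_1,\epsilon y_2$. Dividing by $\epsilon^2$ gives the form
$$\langle1,\ fx,\ a_1\sigma^2+b_1F_1(1,x),\ a_2\sigma^2+b_2F_1(1,x)\rangle.$$
Homogenize its coefficients to bidegrees $(0,0),(2,2),(4,2),(4,2)$ in $(\sigma,t)$. We obtain a flat family of projective varieties over the affine space of all $(\epsilon,b)$. Its very general member is birational to a very general fiber of $\cX$.

At $\epsilon=0$, both $x$ and $F_1(1,x)$ are nonzero constants. So one member $X_0$ has generic fiber
$$\langle1,\ t(t-1),\ g,\ (t-1)g\rangle,\qquad g=\sigma^2-t.$$
It is integral, since the first coefficient vanishes nowhere. Its discriminant is $t$. The class
$$\gamma=(t-1,g)=(t(t-1),g)\in\Br(\bC(\sigma,t))$$
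has nontrivial residue along $t=1$. It stays nonzero over $\bC(X_0)$ because the discriminant is not a square \cite{Ara}.

Let $v$ be a divisorial valuation of $\bC(X_0)$, with completion $K_v$. If $t$ is a square in $K_v$, our form becomes the norm form of $(t-1,g)$. As it is isotropic, $\gamma=0$ over $K_v$. We have the following cases:
\begin{itemize}
\item If $v(t)>0$, then $t-1$ is a square in $K_v$.
\item If $v(t)<0$, then $t(t-1)$ is a square in $K_v$.
\item If $v(t)=0$, and $v(t-1)>0$ or $v(g)>0$, then $t$ is a square in $K_v$.
\item Otherwise $t-1$ is a unit and $v(g)$ is even.
\end{itemize}
In each case the residue of $\gamma$ vanishes, and Schreieder's theorem applies.
\end{proof}

\section{Analysis of Hodge classes}\label{sect:hodge}

Let $T_b$ be the minimal resolution of the double cover of $\bP^1_s\times\bP^1_t$ branched along $\Delta$. It deforms to a smooth double cover with ample branch curve, so it is simply connected. Its function field is the common discriminant extension of the forms \eqref{eqn:forms}. Over this field they become the norm forms of
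$$\alpha_b=(fs,g_1),\qquad\alpha'_b=(s,fg_1).$$
Isotropy of a four-dimensional form can be tested over its discriminant extension. So can similarity of two such forms with the same discriminant \cite{Wad}. With Springer's theorem for $\bC(s,t)\subset\bC(x,t)$, this gives:

\begin{prop}\label{prop:dict}
The bundle $\cX_b$ has a rational section if and only if $\alpha_b=0$, and $\cX'_b$ has one if and only if $\alpha'_b=0$. If $\alpha_b=\alpha'_b$, then $\cX_b$ and $\cX'_b$ are birational.
\end{prop}

The functions $f,s,g_1$ have even order along every curve of the singular double cover. Thus $\alpha_b$ and $\alpha'_b$ can ramify only along the exceptional curves. These are disjoint copies of $\bP^1$, so the residues are unramified on $\bP^1$ and vanish. Hence $\alpha_b,\alpha'_b\in\Br(T_b)[2]$.

Work over a small ball $B^\circ\subset B$. The sublattice of $H^2(T_b,\bZ)$ fixed by the covering involution consists of algebraic classes. Let $\Lambda$ be the quotient by this sublattice, and $P_b\subset\Lambda$ the primitive sublattice of classes of type $(1,1)$. The Kummer sequence gives
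\begin{equation}\label{eqn:kummer}
\Br(T_b)[2]=\Lambda/(2\Lambda+P_b).
\end{equation}
Over the complement of $\Delta\cup\{t=\infty\}$, our symbols are cup products of locally constant classes with coefficients in $\bZ/2$. Being unramified, they extend to $H^2(T_b,\bZ/2)$. So there are classes $\beta,\beta'\in\Lambda/2\Lambda$, independent of $b\in B^\circ$, that map to $\alpha_b,\alpha'_b$.

We use Green's density argument \cite[5.3.4]{Voi}, but we must also exclude further Hodge classes on the resulting loci. Both points follow from a diagonal form of the derivative of the period map; compare \cite{SB}.

\begin{prop}\label{prop:NL}
For each nonzero $\gamma\in\Lambda/2\Lambda$, the set of $b\in B^\circ$ such that $P_b/2P_b=\{0,\gamma\}$ is dense.
\end{prop}

\begin{proof}
Let $\cT=T_{\bP^1\times\bP^1}(-\log\Delta)$, and let $\Delta_j$ be the six components of $\Delta$. The sequence
$$0\ra\cT\ra T_{\bP^1\times\bP^1}\ra\bigoplus\cO_{\Delta_j}(\Delta_j)\ra0$$
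shows that $H^1(\cT)$ consists of displacements of the components modulo automorphisms. Hence the Kodaira--Spencer map $T_bB\ra H^1(\cT)$ is surjective.

Let $\varpi$ be the projection to $\bP^1_t$. On a fiber transverse to $\Delta$, the bundle $\cT$ is an extension of $\cO$ by $\cO(-2)$, whose class is the derivative of the cross-ratio. On a general fiber it is therefore $\cO(-1)^2$. So $\varpi_*\cT=0$, and $\cR=R^1\varpi_*\cT$ has finite length
$$h^1(\cT)=4\cdot1+2\cdot5-6=8.$$
Its support contains the six critical points of the cross-ratio. It also contains the two roots of $f$, since on those fibers $\cT$ surjects onto $\cO(-2)$. Thus $\cR$ has length one at each of eight distinct points $t_1,\dots,t_8$.

By the Hodge theory of cyclic covers \cite{EV}, we have
$$\Lambda^{p,q}=H^q(\Omega^p(\log\Delta)\otimes\cO(-2,-3)),$$
and the derivative of the period map is cup product with $H^1(\cT)$. Now $\Omega^2(\log\Delta)(-2,-3)=\varpi^*\cO(1)$. So $H^1(\cT)\otimes\Lambda^{2,0}\ra\Lambda^{1,1}$ is the multiplication map
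$$H^0(\cR)\otimes H^0(\bP^1,\cO(1))\ra H^0(\cR(1)).$$
Via the intersection form, a class $\lambda$ of type $(1,1)$ is a functional on $H^0(\cR(1))$, with coordinates $\lambda_1,\dots,\lambda_8$. For real $\lambda$, the Hodge locus $Z_\lambda$ is defined by the vanishing of two periods. Their differentials span
$$N_\lambda=\{(\lambda_j\,p(t_j))_j:p\text{ linear}\}\subset H^1(\cT)^\vee.$$

Given $b_0\in B^\circ$, choose a real class of type $(1,1)$ at $b_0$ with all coordinates nonzero. For this class $\dim N_\lambda=2$. Fix a neighborhood of $b_0$. By the implicit function theorem, for every $\lambda$ in some open cone of $\Lambda_\bR$, the locus $Z_\lambda$ meets this neighborhood in a point where all $\lambda_j\ne0$. Near that point it is smooth, with conormal space $N_\lambda$. The cone contains some $\lambda\in\Lambda$ congruent to $\gamma$.

If another class $\lambda'$ has type $(1,1)$ along this germ of $Z_\lambda$, then $N_{\lambda'}\subset N_\lambda$. In an affine coordinate, both $\lambda'_j/\lambda_j$ and $t_j\lambda'_j/\lambda_j$ are then the values at $t_j$ of polynomials of degree at most one. So $\lambda'$ is proportional to $\lambda$. Hence, at a very general point $b$ of the germ, $P_b$ has rank one and contains $\lambda$. As $\gamma\ne0$, we get $P_b/2P_b=\{0,\gamma\}$.
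\end{proof}

\begin{lemm}\label{lemm:indep}
The classes $\beta$, $\beta'$, and $\beta+\beta'$ are nonzero. For very general $b$ we have $\alpha'_b\ne0$.
\end{lemm}

\begin{proof}
If $\beta=0$ or $\beta=\beta'$, then all $\cX_b$, $b\in B^\circ$, are stably rational by Propositions~\ref{prop:dict} and \ref{prop:stable}. This contradicts Proposition~\ref{prop:irr}.

If $q'$ were isotropic for very general $b$, then every specialization of it would be isotropic. But $f=1$, $g_1=t$, $g_2=st$ gives the anisotropic form $\langle1,s,t,st\rangle$. So $\alpha'_b\ne0$ for very general $b$, and $\beta'\ne0$.
\end{proof}

\section{Proof of Theorems~\ref{theo:main} and \ref{theo:stable}}

We take the families of Section~\ref{sect:fam}, and argue on an arbitrary small ball $B^\circ\subset B$.
\begin{enumerate}
\item Every $\cX'_b$ is stably rational by Proposition~\ref{prop:stable}. The very general $\cX_b$ is not, by Proposition~\ref{prop:irr}.
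\item By Lemma~\ref{lemm:indep}, Proposition~\ref{prop:NL} applies to $\gamma=\beta$ and to $\gamma=\beta'$. By \eqref{eqn:kummer} and Proposition~\ref{prop:dict}, the bundles with a rational section are dense in each family. These fibers are rational.
\item Since $B$ is connected and $2K_S+D$ is nef and big, Theorem~\ref{theo:crit} now applies to all fibers. Thus $\cX_b$ is rational exactly when $\alpha_b=0$, and $\cX'_b$ is rational exactly when $\alpha'_b=0$.
\item By Lemma~\ref{lemm:indep}, the very general $\cX'_b$ is not rational. This proves Theorem~\ref{theo:stable}.
\item Apply Proposition~\ref{prop:NL} to $\gamma=\beta+\beta'$. Since $\beta\notin\{0,\gamma\}$, we obtain a dense set of $b$ with $\alpha_b=\alpha'_b\ne0$. Such an $\cX_b$ is birational to $\cX'_b$, hence stably rational. It is not rational, by (3). This proves Theorem~\ref{theo:main}.
\end{enumerate}

\end{document}
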